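\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{mathtools,amssymb,amsthm,dsfont}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\V}[1]{\mathbf{#1}}
\newcommand{\ind}[1]{\mathds{1}_{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}

\title[A phase transition for repulsive radial potentials]{A Phase Transition for Repulsive, Radial, Finite-Range Pair Potentials}
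\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $d\ge 2$ we construct a repulsive, radial, finite-range pair potential whose Gibbs point process has a first-order phase transition. The potential can be a pure constraint: a Poisson process is conditioned to have no two points at a distance in $D$, where $D\subset[0,1]$ is a finite union of intervals of measure arbitrarily close to $1$. It can also be taken bounded and smooth. The proof uses a random choice of $D$, which makes tight clusters of particles behave as distinct species, and a Peierls bound that needs no information about correlations inside the coexisting phases.
\end{abstract}

\maketitle

\section{Introduction}

Can repulsion alone make a gas of identical particles change phase? For hard spheres in $\R^3$, simulations have said yes since the work of Alder and Wainwright~\cite{AW}, but there is no proof in any Euclidean dimension; see the introduction of~\cite{BMP}. Rigorous results on repulsive gases mostly identify activities at which no transition occurs. For instance, Helmuth, Pappik and Perkins~\cite{HPP} showed that a repulsive gas of range $R$, with interactions of any arity, has an analytic pressure for $|\lambda|<(eB_R)^{-1}$, where $B_R$ is the volume of a ball of radius $R$. They went on to ask how the first singularity on the positive axis depends on the interaction.

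This paper is about the question that comes before theirs: whether such a singularity occurs at all. Consider the potentials that share the basic features of hard spheres. They act on pairs, are repulsive, have finite range, and are invariant under all isometries of $\R^d$. To our knowledge, no potential in this class was known to produce a phase transition. Repulsive radial potentials with \emph{no} transition at any activity have recently been found~\cite{GJMPPS}.

We show that the class does contain potentials with a first-order transition, in every dimension $d\ge2$. One of them is obtained from hard spheres by permitting a set of distances of arbitrarily small measure.

\subsection{Models and main result}

A \emph{repulsive radial pair potential} is a measurable function $\phi\colon[0,\infty)\to[0,\infty]$. It has \emph{range} at most $R$ if $\phi(r)=0$ for $r>R$. For a bounded region $\Lambda\subset\R^d$ and an \emph{activity} $\lambda>0$, the partition function is
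\begin{equation*}
Z_\Lambda(\lambda)\coloneqq\sum_{k\ge0}\frac{\lambda^k}{k!}\int_{\Lambda^k}\exp\Big(-\sum_{a<b}\phi(|x_a-x_b|)\Big)\,\diff x_1\cdots\diff x_k .
\end{equation*}
If $\phi$ has finite range, the \emph{pressure} $p(\lambda)\coloneqq\lim_{t\to\infty}t^{-d}\log Z_{[0,t)^d}(\lambda)$ exists and is a convex function of $\log\lambda$~\cite{RuelleBook}. Its left and right derivatives with respect to $\log\lambda$ are the \emph{densities} $\varrho_-(\lambda)\le\varrho_+(\lambda)$. There is a \emph{first-order phase transition} at $\lambda$ if they differ.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\eta>0$. There are a finite union of intervals $D\subset[0,1]$ of Lebesgue measure at least $1-\eta$, and a number $\eta'>0$, with the following property. Let $\phi$ be a repulsive radial pair potential that vanishes outside $D$ and satisfies
\begin{equation*}
\int_D e^{-\phi(r)}\,\diff r\le\eta'.
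\end{equation*}
Then there is an activity $\lambda_c\in(0,\infty)$ such that
\begin{equation*}
\varrho_+(\lambda_c)\ge2\varrho_-(\lambda_c)>0 .
\end{equation*}
At $\lambda_c$ there are two translation-invariant Gibbs measures, with densities $\varrho_-(\lambda_c)$ and $\varrho_+(\lambda_c)$.
\end{theorem}

The restriction $d\ge2$ is needed, since finite-range repulsive gases on the line have no phase transition.

\begin{example}
Take $\phi=\infty$ on $D$. The gas is then a Poisson process conditioned to have no two points at a distance in $D$. The hard sphere gas is the same model with $D$ replaced by $[0,1]$.
\end{example}

\begin{example}
Let $\psi\ge0$ be smooth, positive on the interior of $D$, zero outside $D$, and such that $x\mapsto\psi(|x|)$ is smooth on $\R^d$. By dominated convergence, Theorem~\ref{thm:main} applies to $\beta\psi$ for all large $\beta$. So a nonnegative radial pair potential in $C_c^\infty(\R^d)$ can have a first-order transition at every sufficiently low temperature.
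\end{example}

\subsection{Discussion and Comparison with Existing Results}

\subsubsection{Prior results}

Phase transitions in the continuum were first proved for mixtures, by Ruelle~\cite{RuelleWR} for the Widom--Rowlinson model; see~\cite{GH} for continuum Potts models. For a single species, Lebowitz, Mazel and Presutti~\cite{LMP} combined a pair attraction with a four-body repulsion, and Dereudre and Renaud-Chan~\cite{DRC} treated a class of saturated multi-body interactions.

There are also results for pair potentials. Johansson~\cite{Joh} used a slowly decaying attraction in one dimension. He, Jauslin, Lebowitz and Peled~\cite{HJLP} used a finite-range attraction that acts within the cubes of a fixed partition of space. Two recent preprints~\cite{OAI1,OAI2} construct stable radial pair potentials in $\R^3$ whose free energy has a kink in the temperature; these potentials are not claimed to be repulsive or of finite range. The closest result for a repulsive isotropic gas is due to Bowen, Michelen and Perkins~\cite{BMP}, who proved non-uniqueness for hard disks in the hyperbolic plane. Their argument depends on non-amenability and does not apply in $\R^d$.

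In the opposite direction, a repulsive pair potential has no transition for $\lambda<e/C_\phi$, where $C_\phi=\int(1-e^{-\phi(|x|)})\,\diff x$~\cite{MP}. G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller~\cite{GJMPPS} extended this to a spectral threshold, which is infinite when $1-e^{-\phi(|x|)}$ is positive definite. Theorem~\ref{thm:main} shows that repulsion, isotropy and finite range cannot replace such a hypothesis.

\subsubsection{Proof techniques}

The set $D$ has two parts. At short distances it forces the particles into tiny clusters of bounded size that keep away from one another. At high activity these clusters are almost close packed, but each can still choose how many particles it contains. (That repulsion can cause clustering is well known in physics, see e.g.~\cite{Likos}.) At longer distances $D$ consists of thin random shells. They are arranged so that two single particles are compatible with probability about $e^{-a}$, and any other two clusters with probability about $e^{-2a}$, where $a$ depends on the distance. Relative to a uniform repulsion, single particles therefore attract each other. The cluster sizes behave like ferromagnetic Ising spins carried by a dense packing, in a field set by the activity.

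There are two difficulties. First, the shells are chosen only once, so these probabilities are merely averages. We show that one realization of $D$ reproduces the averages in every environment when a cluster is moved within a small cell (Proposition~\ref{prop:shells}). Resampling the clusters in a fixed order then turns the gas, exactly, into a lattice model with the averaged interaction and a small local correction (Proposition~\ref{prop:rep}).

Second, we know almost nothing about the packing that carries the spins. Pirogov--Sinai theory~\cite{PS,Zah}, and its extension to restricted ensembles~\cite{BKL}, require convergent expansions in each phase, and none is available here. We use a different argument (Theorem~\ref{thm:peierls}). Among all regions, choose one that maximizes the free energy per site after a penalty for its boundary. Maximality gives a Peierls bound in that region. Gluing the region to a random translate of itself, and using Shearer's entropy inequality~\cite{CGFS}, then shows that it must be the whole torus. The last step, from a forbidden interval of densities to a jump, follows the idea of Koteck\'y and Shlosman~\cite{KS}.

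\subsubsection{Further discussion}

The activity $\lambda_c$ that we produce tends to infinity as $\eta\to0$, so Theorem~\ref{thm:main} does not give a transition for hard spheres themselves. It also leaves open the comparison between $k$-body and $(k-1)$-body hard spheres raised in~\cite{HPP}. The set $D$ is found by the probabilistic method, and we do not determine whether either phase is crystalline.

Throughout, ``repulsive'' means nonnegative, as in~\cite{HPP,MP,GJMPPS}. Our potentials oscillate rapidly and are not decreasing. Finding a decreasing radial potential with a transition is a natural next step towards hard spheres.

\section{General setting and definitions}

\subsection{The gas on a torus}

Let $\phi$ be repulsive with range $R$. For $t>2R$, the partition function on the flat torus of side $t$ lies between $Z_{[0,t-R)^d}$ and $Z_{[0,t)^d}$. The pressure can therefore be computed on tori. We use two standard consequences.

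\begin{lemma}\label{lem:standard}
If $\varrho_-(\lambda)=\varrho_+(\lambda)$, then as $t\to\infty$ the number of particles per unit volume on the torus converges to this value, in probability and in mean. For every $\lambda>0$ there are translation-invariant Gibbs measures with densities $\varrho_-(\lambda)$ and $\varrho_+(\lambda)$.
\end{lemma}

\begin{proof}
The logarithmic moment generating function of the particle number, divided by $t^d$, converges to $s\mapsto p(\lambda e^s)-p(\lambda)$. The first claim follows from Chernoff's bound. For the second, take points of differentiability $\lambda_k\uparrow\lambda$ or $\lambda_k\downarrow\lambda$, and tori so large that the mean densities converge to $\varrho_-(\lambda)$ or $\varrho_+(\lambda)$. The $m$-point correlation functions are at most $\lambda_k^m$. Hence a subsequence converges locally, together with its densities. The limit is translation invariant, and it is a Gibbs measure because the range is finite; see~\cite{Der}.
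\end{proof}

\subsection{Lattice models}

Let $\T=(\Z/n\Z)^d$ with $n\ge4$. Distances in $\T$ are measured in the sup norm, and sites at distance one are joined by an edge, written $i\sim j$. The degree is $\Delta=3^d-1$. For $V\subset\T$, let $\partial V$ be the set of edges with exactly one endpoint in $V$.

A \emph{lattice model} consists of a standard probability space $(S,\pi)$ of \emph{spins} and a translation-invariant family of measurable terms with values in $[0,\infty]$:
\begin{itemize}[noitemsep]
\item a term $u(\omega_i)$ for each site;
\item a term $v_{ij}(\omega_i,\omega_j)=v_{ji}(\omega_j,\omega_i)$ for each edge;
\item a term $f_X(\omega_X)$ for each non-empty connected set $X\subset\T$.
\end{itemize}
Let $H_V$ be the sum of the terms whose sites all lie in $V$. The Gibbs measure is proportional to $e^{-H_\T}\pi^\T$.

\begin{definition}\label{def:bistable}
Put $b=1/(50\Delta^2)$. A lattice model is \emph{$\tau$-bistable} if there are a measurable partition $S=S^+\cup S^-$ into two \emph{signs}, a measurable set $G$ of \emph{good} spins, and measurable sets $I^\pm\subset G\cap S^\pm$ of \emph{ideal} spins, such that the following hold for each sign $s$ and all $i\sim j$.
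\begin{enumerate}[(B1)]
\item $u\ge\tau$ outside $G$, and $v_{ij}\ge\tau$ if its arguments have different signs.
\item $\pi(I^s)\ge e^{-b\tau}$, $u\le b\tau$ on $I^s$, and $v_{ij}\le b\tau$ on $I^s\times I^s$. Also $v_{ij}\le\tau^2$ whenever one argument is ideal.
\item $v_{ij}(\omega^*,\omega')\le v_{ij}(\omega,\omega')+b\tau$ for all $\omega^*\in I^s$ and $\omega,\omega'\in G\cap S^s$.
\item $\sum_{X\ni i}\sup f_X\le b\tau$.
\end{enumerate}
\end{definition}

We write $\sigma_i$ for the sign of $\omega_i$. No symmetry between the signs is assumed. The quantity $b\tau$ will be large, so spins of the same sign may interact strongly.

\subsection{Entropy}

For a probability measure $\nu$ on $S^V$, or a random variable with this law, $\Ent$ denotes relative entropy with respect to $\pi^V$. If $\nu$ is supported on $\Omega\subset S^V$, the variational principle says that
\begin{equation}\label{eq:var}
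\log\int_\Omega e^{-H_V}\,\diff\pi^V\ge-\Ent(\nu)-\nu(H_V),
\end{equation}
with equality for the Gibbs measure on $\Omega$. We also use Shearer's inequality in the following form. If $W\subset V$ is a random set that contains each site with probability at most $q$, then the marginals $\nu_W$ satisfy
\begin{equation}\label{eq:shearer}
\E\Ent(\nu_W)\le q\Ent(\nu).
\end{equation}
To see this, order the sites. The chain rule gives $\Ent(\nu)=\sum_i\mathsf e_i$, where $\mathsf e_i\ge0$ is the mean relative entropy of $\omega_i$ given the earlier spins. By convexity, conditioning on fewer spins can only decrease $\mathsf e_i$. Hence $\Ent(\nu_W)\le\sum_{i\in W}\mathsf e_i$, and~\eqref{eq:shearer} follows.

\section{A Peierls bound for bistable models}

This section proves that a bistable model has long-range order.

\begin{theorem}\label{thm:peierls}
Let $d\ge2$. There is a $\tau_0=\tau_0(d)$ such that, for $\tau\ge\tau_0$, the Gibbs measure of any $\tau$-bistable model satisfies
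\begin{equation*}
\Prob(\omega_i\notin G\text{ or }\sigma_i\ne\sigma_j)\le e^{-\tau/4}\qquad\text{for all }i,j\in\T .
\end{equation*}
\end{theorem}

We need one counting estimate, whose proof is in Appendix~\ref{apx:count}. Given a non-empty set $Y\subset\T$ and a site $i\notin Y$, let $\mathcal A(i,Y)$ be the family of connected sets $A$ with $i\in A$ and $A\cap Y=\emptyset$ such that every component of $\T\setminus A$ meets $Y$.

\begin{lemma}\label{lem:count}
If $d\ge2$ and $\tau$ is large in terms of $d$, then $\sum_{A\in\mathcal A(i,Y)}e^{-\tau|\partial A|/2}\le e^{-\tau/3}$.
\end{lemma}

\subsubsection*{An extremal region}

Let $\Omega^s(V)\subset S^V$ be the set of configurations in which every site with a neighbor outside $V$ has sign $s$. Put
\begin{equation*}
Z^s(V)\coloneqq\int_{\Omega^s(V)}e^{-H_V}\,\diff\pi^V,\qquad Z^s(\emptyset)\coloneqq1 .
\end{equation*}
These numbers lie in $(0,1]$ by (B2) and (B4). Both $Z^+(\T)$ and $Z^-(\T)$ equal the full partition function. Let $\gamma=\tau/(4\Delta)$ and
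\begin{equation*}
a\coloneqq\max_{V\ne\emptyset,\ s=\pm}\frac{\log Z^s(V)-\gamma|\partial V|}{|V|}.
\end{equation*}
Fix a maximizer $(V,s)$, and let $\nu$ be the Gibbs measure on $\Omega^s(V)$. Then
\begin{equation}\label{eq:extremal}
\log Z^\pm(U)\le a|U|+\gamma|\partial U|\ \text{ for all }U\subset\T,\qquad\log Z^s(V)=a|V|+\gamma|\partial V| .
\end{equation}
Restricting $Z^+(\T)$ to spins in $I^+$ shows that $a\ge-(3+\Delta)b\tau\ge-\tau/4$.

\begin{lemma}\label{lem:pure}
Let $\tau$ be large. If $V\ne\T$, then $\nu(\omega_i\notin G\cap S^s)\le e^{-\tau/4}$ for all $i\in V$. If $V=\T$, then the conclusion of Theorem~\ref{thm:peierls} holds.
\end{lemma}

\begin{proof}
If $V\ne\T$, let $Y=\T\setminus V$ and give the sites of $Y$ the sign $s$. If $V=\T$, let $Y=\{j\}$; in this case the argument applies to both values of $s$.

Suppose that $\sigma=s$ on $Y$ and $\sigma_i=-s$. Let $O$ be the set of sites joined to $Y$ by a path of sites of sign $s$, and let $A$ be the component of $\T\setminus O$ containing $i$. Every edge of $\partial A$ joins a site of $A$ of sign $-s$ to a site of $O$. It follows that $A\in\mathcal A(i,Y)$. Moreover, these edges lie inside $V$, since the sites of $V$ adjacent to $\T\setminus V$ have sign $s$. Thus $|\partial(V\setminus A)|=|\partial V|+|\partial A|$, and the restrictions of $\omega$ to $A$ and $V\setminus A$ lie in $\Omega^{-s}(A)$ and $\Omega^s(V\setminus A)$.

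All terms are nonnegative, so (B1) gives $H_V\ge H_A+H_{V\setminus A}+\tau|\partial A|$. By~\eqref{eq:extremal}, a given set $A$ arises with probability at most
\begin{equation*}
e^{-\tau|\partial A|}\,\frac{Z^{-s}(A)Z^s(V\setminus A)}{Z^s(V)}\le e^{-(\tau-2\gamma)|\partial A|}\le e^{-\tau|\partial A|/2}.
\end{equation*}
Lemma~\ref{lem:count} now gives $\nu(\sigma=s\text{ on }Y,\ \sigma_i=-s)\le e^{-\tau/3}$.

Similarly, the probability that $\omega_i\notin G$ while all neighbors of $i$ in $V$ have sign $s$ is at most
\begin{equation*}
e^{-\tau}\,\frac{Z^s(V\setminus\{i\})}{Z^s(V)}\le e^{-\tau-a+\Delta\gamma}\le e^{-\tau/2}.
\end{equation*}
A union bound over $i$ and its neighbors, and over $s$ if $V=\T$, bounds the probability in the lemma by $2(\Delta+1)e^{-\tau/3}+2e^{-\tau/2}\le e^{-\tau/4}$.
\end{proof}

\subsubsection*{Gluing}

It remains to show that the extremal region has no boundary.

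\begin{proof}[Proof of Theorem~\ref{thm:peierls}]
Suppose that $V\ne\T$. For $t\in\T$ put $W=(V+t)\setminus V$ and $U=V\cup W$. Let the \emph{seam} $\Sigma$ be the set of endpoints of the edges between $V$ and $W$. Let $\omega$ have law $\nu$, and let $\omega'$ be an independent copy translated by $t$. Define a configuration $\xi$ on $U$ as follows. It equals $\omega$ on $V\setminus\Sigma$ and $\omega'$ on $W\setminus\Sigma$, and on $\Sigma$ it consists of independent samples from $\pi(\cdot\mid I^s)$.

A site of $V$ or $W$ with a neighbor outside $U$ has a neighbor outside $V$ or $V+t$, respectively. Hence $\xi\in\Omega^s(U)$. By independence, (B2), and~\eqref{eq:shearer} with $q=1$,
\begin{equation*}
\Ent(\xi)\le\Ent(\nu)+\Ent(\omega'_W)+b\tau|\Sigma| .
\end{equation*}

Next we bound $H_U(\xi)$. The sites of a term form a connected set. A term that avoids $\Sigma$ therefore lies within $V$ or within $W$, and equals the corresponding term of $H_V(\omega)$ or $H_W(\omega')$. The terms $u$ and $f_X$ that meet $\Sigma$ contribute at most $2b\tau|\Sigma|$, and an edge within $\Sigma$ contributes at most $b\tau$. An edge $ij$ with $i\in\Sigma$ and $j\notin\Sigma$ lies within $V$ or within $W$. In the first case, (B2), (B3) and Lemma~\ref{lem:pure} give
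\begin{equation*}
\E v_{ij}(\xi_i,\xi_j)\le\E v_{ij}(\omega_i,\omega_j)+b\tau+2\tau^2e^{-\tau/4}\le\E v_{ij}(\omega_i,\omega_j)+2b\tau .
\end{equation*}
The second case is the same with $\omega'$ in place of $\omega$. Thus
\begin{equation*}
\E H_U(\xi)\le\nu(H_V)+\E H_W(\omega')+(2+2\Delta)b\tau|\Sigma| .
\end{equation*}
Since $3+2\Delta\le5\Delta/2$, the variational principle~\eqref{eq:var} yields
\begin{equation}\label{eq:glued}
\log Z^s(U)\ge\log Z^s(V)-\Ent(\omega'_W)-\E H_W(\omega')-\tfrac52\Delta b\tau|\Sigma| .
\end{equation}

Now choose $t$ uniformly, and put $\theta=|V|/|\T|$. Each site of $V$ belongs to $W-t$ with probability $1-\theta$, so each term of $H_V$ lies within $W-t$ with probability at most $1-\theta$. By~\eqref{eq:shearer} and the nonnegativity of the terms, the average of $\Ent(\omega'_W)+\E H_W(\omega')$ is at most
\begin{equation*}
(1-\theta)\big(\Ent(\nu)+\nu(H_V)\big)=-(1-\theta)\log Z^s(V).
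\end{equation*}
The average number of edges between $V$ and $W$ is $\theta|\partial V|$. So~\eqref{eq:glued} gives
\begin{equation*}
\E_t\log Z^s(U)\ge(2-\theta)\log Z^s(V)-5\Delta b\tau\,\theta|\partial V| .
\end{equation*}

On the other hand, $\E_t|U|=(2-\theta)|V|$. An edge of $\partial U$ is either an edge of $\partial V$ whose outer endpoint is not in $V+t$, or an edge of $\partial(V+t)$ whose outer endpoint is not in $V$. Hence $\E_t|\partial U|\le2(1-\theta)|\partial V|$, and~\eqref{eq:extremal} gives
\begin{equation*}
\E_t\log Z^s(U)\le(2-\theta)\log Z^s(V)-\gamma\,\theta|\partial V| .
\end{equation*}
As $\theta|\partial V|>0$, we obtain $\tau/(4\Delta)=\gamma\le5\Delta b\tau=\tau/(10\Delta)$, a contradiction. So $V=\T$, and Lemma~\ref{lem:pure} completes the proof.
\end{proof}

\section{A lattice representation of the gas}\label{sec:rep}

We construct a set $D\subset[0,\ell/4]$ and rescale it at the end. There are three parameters, chosen in the following order: a small $\kappa>0$ depending only on $d$; a large multiple $\ell$ of $4$; and a small $\delta$, the reciprocal of an integer. Every statement below holds once each parameter is sufficiently small or large in terms of the earlier ones. Positive constants $C,c$ depend only on $d$. Constants $C_\ell$, and those implicit in $O(\cdot)$, may also depend on $\kappa$ and $\ell$, but on nothing else. Put
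\begin{equation*}
L=\log(1/\delta),\qquad\eps=\delta^4,\qquad\alpha=\kappa L\ell^{-d},\qquad J(r)=\max(1-4r/\ell,0).
\end{equation*}
The forbidden distances are
\begin{equation}\label{eq:D}
D\coloneqq[0,\eps/2)\cup(\eps,1)\cup D_1 ,
\end{equation}
where $D_1\subset[1,\ell/4]$ is chosen in Proposition~\ref{prop:shells}. We write the activity as $\lambda=\eps^{-d}e^h$.

\subsubsection*{Clusters}

A \emph{cluster} of \emph{mass} $m=m(\V x)$ is a tuple $\V x=(x_1,\dots,x_m)$ with $\eps/2\le|x_a-x_b|\le\eps$ for all $a\ne b$. Its \emph{anchor} is $x_1$. A cluster of mass one is a \emph{monomer}. Let $M$ be the largest mass for which the clusters have positive Lebesgue measure. Then $M$ is finite and depends only on $d$, and $M\ge3$ because $d\ge2$. Larger masses form a null set and are ignored.

Two clusters are \emph{separated} if all distances between their particles are at least $1$. They are \emph{compatible} if, in addition, none of these distances is in $D_1$. Since $2\eps<1$, a finite set with no distance in $D$ splits into pairwise compatible clusters, uniquely up to the order of the particles in each cluster.

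Let $\mathsf m$ be the measure on clusters that equals $\eps^{-d(m-1)}(m!)^{-1}\diff x_1\cdots\diff x_m$ on those of mass $m$. Under $\mathsf m$, the anchors of the clusters of mass $m\le M$ are distributed as a positive multiple of Lebesgue measure, and this multiple does not depend on $\delta$. Let $\Pi=\sum_k\mathsf m^{\otimes k}/k!$, viewed as a measure on finite sets of clusters. On configurations with no distance in $D$, the measure $\sum_k\lambda^k\diff x_1\cdots\diff x_k/k!$ then becomes
\begin{equation}\label{eq:clustergas}
\ind{\text{pairwise compatible}}\prod_{\V x}e^{4dL+hm(\V x)}\,\diff\Pi .
\end{equation}

\subsubsection*{Random shells}

Divide space into \emph{cells} $\delta z+[0,\delta)^d$ with $z\in\Z^d$. A \emph{uniform} cluster of mass $m$ in a cell $Q$ is a sample from $\mathsf m$, restricted to the clusters of mass $m$ anchored in $Q$ and normalized. The averaged interaction is
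\begin{equation*}
g(\V x,\V y)\coloneqq\alpha J(|x_1-y_1|)\min\big(m(\V x)m(\V y),2\big).
\end{equation*}

\begin{proposition}\label{prop:shells}
There is a finite union of intervals $D_1\subset[1,\ell/4]$, whose complement in $[1,\ell/4]$ has measure at most $\ell/\alpha$, with the following property. Let $Q$ be a cell and $m\le M$. Let $\V y_1,\dots,\V y_N$ be pairwise separated clusters, each separated from every cluster anchored in $Q$. Let $q$ be the probability that a uniform cluster of mass $m$ in $Q$ is compatible with all of them. Then for every cluster $\V x^0$ of mass $m$ anchored in $Q$,
\begin{equation*}
\Big|\log q+\sum_jg(\V x^0,\V y_j)\Big|\le C_\ell .
\end{equation*}
\end{proposition}

\begin{proof}
Divide $[1,\infty)$ into \emph{coarse} intervals of length $\delta^2$, and these into \emph{fine} intervals of length $\delta^8$. Treat the coarse intervals independently. For one with left endpoint $r$, put $a=\alpha J(r)$. With probability $e^{-2a}$, allow the whole interval. Otherwise allow each of its fine intervals independently with probability $e^{-a}$. Let $D_1$ be the union of the fine intervals that are not allowed; then $D_1\subset[1,\ell/4]$. Any $k\ge1$ distinct fine intervals in one coarse interval are all allowed with probability
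\begin{equation}\label{eq:allowed}
e^{-2a}+(1-e^{-2a})e^{-ka}\in\big[e^{-a\min(k,2)},\,2e^{-a\min(k,2)}\big].
\end{equation}
In particular, the expected measure of $[1,\ell/4]\setminus D_1$ is at most $\int_0^{\ell/4}2e^{-\alpha J(r)}\diff r\le\ell/(2\alpha)$. So the bound on this measure holds with probability at least $1/2$. We show that the other property holds with probability tending to one as $\delta\to0$.

By translation invariance we may fix $Q$. Clusters anchored at distance more than $\ell/4+1$ from $Q$ play no role, so we may assume there are none. Then $N\le C\ell^d$, and for small $\kappa$,
\begin{equation*}
q_0\coloneqq\exp\Big(-\sum_jg(\V x^0,\V y_j)\Big)\ge e^{-C\kappa L}\ge\delta^{1/10}.
\end{equation*}
Moving the anchors by $O(\delta)$ changes $\log q_0$ by $O(\alpha\delta)$, which tends to zero.

We use two facts about a point $x$ that is uniform in a cube of side $s\le1$.
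\begin{enumerate}[(i)]
\item For any $y$, the distance $|x-y|$ has density at most $2d/s$. Indeed, the part of a sphere inside a cube has area at most the surface area of the cube.
\item If $y\ne y'$ are within distance $\ell$ of the cube, then $\big||x-y|-|x-y'|\big|\le t$ has probability $O(t/(s|y-y'|))$. Indeed, $|x-y|^2-|x-y'|^2$ is affine in $x$ with gradient of length $2|y-y'|$.
\end{enumerate}
Let $\V x$ be the uniform cluster. Given the differences $x_a-x_1$, each particle $x_a$ is uniform in a cube of side $\delta$. Write $y_{j,b}$ for the particles of $\V y_j$.

\emph{The mean of $q$.} Outside an event of probability $O(\delta)$, the cluster $\V x$ has the following three properties.
\begin{enumerate}[(a)]
\item For each $j$, all the distances $|x_a-y_{j,b}|$ lie in one coarse interval. This fails only if $|x_1-y_{j,1}|$ is within $2\eps$ of $\delta^2\Z$. As this distance ranges over an interval of length $O(\delta)$, the probability is $O(\eps/\delta^2)$ by (i).
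\item Different $j$ give different coarse intervals. By (ii) and $|y_{j,1}-y_{j',1}|\ge1$, this fails with probability $O(\delta^2/\delta)$.
\item For each $j$, the $m\cdot m(\V y_j)$ distances lie in distinct fine intervals. For two distances from the same $x_a$, use (ii) and $|y_{j,b}-y_{j,b'}|\ge\eps/2$ to get the bound $O(\delta^8/(\delta\eps))$. For distances from $x_a$ and $x_{a'}$ with $a>a'$, note that $(x_2-x_1,\dots,x_m-x_1)$ has density at most $C$ with respect to the uniform law on $[-\eps,\eps]^{d(m-1)}$. Under that law, condition on all particles but $x_a$ and use (i) to get the bound $O(\delta^8/\eps)$.
\end{enumerate}
For such $\V x$, independence and~\eqref{eq:allowed} show that the probability over $D_1$ of being compatible with every $\V y_j$ lies between $q_0/2$ and $2^{N+1}q_0$. Hence
\begin{equation*}
q_0/2-O(\delta)\le\E q\le2^{N+1}q_0+O(\delta).
\end{equation*}

\emph{Concentration.} The number $q$ depends on the outcomes in $O(1/\delta)$ coarse intervals. By (i), changing one outcome changes $q$ by $O(\delta)$. McDiarmid's inequality~\cite{McD} gives
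\begin{equation*}
\Prob\big(|q-\E q|>\delta^{1/4}\big)\le2\exp\big(-\delta^{-1/2}/C_\ell\big).
\end{equation*}

\emph{Uniformity.} For each of the finitely many choices of $N$ and of the masses, the admissible tuples $(\V y_1,\dots,\V y_N)$ form a bounded set in dimension at most $C_\ell$. This set has a $\delta^9$-dense subset of size at most $\delta^{-C_\ell}$. With probability tending to one, $|q-\E q|\le\delta^{1/4}$ at all points of these subsets. Finally, moving the particles $y_{j,b}$ by at most $\delta^9$ affects compatibility only if some distance is within $\delta^9$ of $\delta^8\Z$. By (i), it therefore changes $q$ by $O(\delta)$, whatever $D_1$ is. Since $\delta^{1/4}$ is much smaller than $q_0$, the proposition follows.
\end{proof}

From now on $D_1$ is fixed.

\subsubsection*{Spins}

Consider the gas on the torus of side $n\ell$, divided into \emph{blocks} $B_i=\ell i+B$ for $i\in\T$, where $B=[0,\ell)^d$. Each block consists of $2^d$ \emph{sub-blocks} of side $\ell/2$. We color these $1,\dots,2^d$ according to their position in the block, so that distinct sub-blocks that touch have different colors.

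A \emph{spin} is a set of pairwise separated clusters anchored in $B$, together with a \emph{seed} in $[0,1]$ for each sub-block. The spin $\omega_i$ is placed in $B_i$ by translation. The cell of a cluster is the cell of its anchor. A cluster in a spin is
\begin{itemize}[noitemsep]
\item \emph{marginal} if its cell is within distance $2$ of the complement of the block;
\item \emph{jammed} if it is not marginal and its cell is within distance $1+2\eps$ of the cell of another cluster of the spin;
\item \emph{free} otherwise.
\end{itemize}
Marginal and jammed clusters are called \emph{frozen}. The classification depends only on the cells. A free cluster remains separated from all other clusters, in every block, when it is replaced by another cluster anchored in the same cell.

Let $\mathsf j(\omega)$ be the number of jammed clusters in the spin $\omega$. Under $\pi$, the seeds are independent and uniform. Independently of them, the set of clusters has law $\mathcal N^{-1}\delta^{-\mathsf j/2}\Pi$, restricted to pairwise separated clusters anchored in $B$. The normalizing constant satisfies
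\begin{equation}\label{eq:norm}
1\le\mathcal N\le C_\ell .
\end{equation}
The lower bound comes from the empty set. For the upper bound, join two clusters if their cells are within distance $1+2\eps$, and take a spanning forest of this graph. No jammed cluster is isolated, so the forest has at least $\mathsf j/2$ edges. Along each edge the distance between the anchors lies in $[1,1+C\delta]$. Hence the configurations containing a given labeled forest with $k$ edges have measure $O(\delta^k)$. There are $O(1)$ forests, and~\eqref{eq:norm} follows.

\subsubsection*{The representation}

If at least one of $\V x,\V y$ is free, put $\tilde g(\V x,\V y)=g(\V x,\V y)$. If both are frozen, put $\tilde g(\V x,\V y)=0$ when they are compatible and $\tilde g(\V x,\V y)=\infty$ otherwise. For $\omega\in S^\T$ define
\begin{equation*}
K_h(\omega)\coloneqq-\sum_{\V x}\big(4dL+hm(\V x)\big)+\frac L2\sum_i\mathsf j(\omega_i)+\sum_{\{\V x,\V y\}}\tilde g(\V x,\V y),
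\end{equation*}
where the first and last sums run over the clusters of $\omega$ and their unordered pairs.

\begin{proposition}\label{prop:rep}
There is an $\eta'>0$, depending on $\kappa,\ell,\delta$, such that the following holds whenever $\phi$ vanishes outside $D$, $\int_De^{-\phi(r)}\diff r\le\eta'$, and $|h|\le L$. There is a translation-invariant family of terms $f_X\ge0$, indexed by connected sets and satisfying $\sum_{X\ni i}\sup f_X\le C_\ell$, such that the partition function of the gas on the torus of side $n\ell$ equals
\begin{equation}\label{eq:rep}
e^{O(|\T|)}\int e^{-K_h-\sum_Xf_X}\,\diff\pi^\T .
\end{equation}
Moreover, the gas can be coupled with the probability measure defined by~\eqref{eq:rep} so that its number of particles is $\sum_{\V x}m(\V x)+N'$, where $N'\ge0$ and $\E N'\le|\T|$.
\end{proposition}

To treat finite potentials, call a particle a \emph{defect} if its distance to some other particle is in $D$. The other particles form a configuration $\mathcal X$ with no distance in $D$, and they do not interact with the defects. Integrating out the defects multiplies the weight~\eqref{eq:clustergas} of $\mathcal X$ by a factor $\Xi(\mathcal X)\ge1$. This factor is $1$ if $\phi=\infty$ on $D$. In general it is described by the next lemma, proved in Appendix~\ref{apx:defects}.

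\begin{lemma}\label{lem:defects}
If $\eta'$ is small enough and $|h|\le L$, then the expected number of defects is at most $|\T|$, and $\log\Xi=\sum_\Gamma\Phi_\Gamma$. Here $\Gamma$ ranges over the connected subsets of $\T$, the family $(\Phi_\Gamma)$ is translation invariant, $\Phi_\Gamma$ depends only on the particles in blocks within distance one of $\Gamma$, and $\sum_{\Gamma\ni i}\sup|\Phi_\Gamma|\le1$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:rep}]
By~\eqref{eq:clustergas}, the partition function is
\begin{equation}\label{eq:start}
\mathcal N^{|\T|}\int\prod_{\V x}e^{4dL+hm(\V x)}\prod_i\delta^{\mathsf j(\omega_i)/2}\;\ind{\text{pairwise compatible}}\;\Xi(\omega)\,\pi^\T(\diff\omega).
\end{equation}
The \emph{skeleton} of $\omega$ consists of its frozen clusters and of the cell and mass of each free cluster. Given the skeleton, the free clusters are independent and uniform under $\pi^\T$. The two products in~\eqref{eq:start} depend only on the skeleton. Fix a skeleton whose frozen clusters are pairwise compatible; other skeletons contribute zero to both~\eqref{eq:rep} and~\eqref{eq:start}.

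Only clusters in equal or touching sub-blocks can be incompatible or have $g\ne0$. We assign each such pair with a free member to one sub-block. If exactly one member is free, choose its sub-block. If both are free, choose whichever of their sub-blocks has the larger color; if the colors agree, the sub-blocks coincide. Let $\mathcal P_O$ be the set of pairs assigned to the sub-block $O$.

Now replace the free clusters by new ones with the same cells and masses, working through the colors in increasing order. When we reach $O$, every member of a pair in $\mathcal P_O$ other than the free clusters of $O$ is already in its final position. Let $z_O$ be the probability that all pairs in $\mathcal P_O$ are compatible if the free clusters of $O$ are sampled uniformly. Use the seed of $O$ to sample them from the uniform law conditioned on this event, by a measurable rule that is the same in each block. Call the final configuration $\Psi(\omega)$. The density of the new free clusters with respect to the uniform law is $\ind{\text{pairwise compatible}}/\prod_Oz_O$. Therefore, for every function $F\ge0$ of the clusters,
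\begin{equation}\label{eq:resample}
\E\big[F(\omega)\ind{\text{pairwise compatible}}\,\big|\,\text{skeleton}\big]=\E\Big[F(\Psi(\omega))\prod_Oz_O\,\Big|\,\text{skeleton}\Big].
\end{equation}

Apply Proposition~\ref{prop:shells} to the free clusters of $O$ one at a time. This gives
\begin{equation*}
z_O=\exp\Big(-\sum_{\{\V x,\V y\}\in\mathcal P_O}g(\V x,\V y)-f_O\Big),\qquad|f_O|\le C_\ell .
\end{equation*}
In particular $z_O>0$. In this formula we evaluate $g$ at the original clusters of $\omega$, which is permitted because moving anchors within their cells changes $g$ by $O(\alpha\delta)$.

There are $2^d$ colors, so $f_O$ and the new clusters in $O$ depend only on the spins within distance $2^d$ of the block of $O$. To define them locally for every $\omega$, we leave $O$ unchanged and put $f_O=0$ whenever two clusters in $O$ or the sub-blocks touching it fail to be separated. Such clusters are frozen, so this affects only configurations with $K_h=\infty$.

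By~\eqref{eq:resample} with $F=\Xi$, the integrand of~\eqref{eq:start} may be replaced by
\begin{equation*}
\exp\Big(-K_h(\omega)-\sum_Of_O(\omega)+\sum_\Gamma\Phi_\Gamma(\Psi(\omega))\Big).
\end{equation*}
Regard $f_O$ as a term on the $2^d$-neighborhood of its block, and $-\Phi_\Gamma\circ\Psi$ as a term on the $(2^d+2)$-neighborhood of $\Gamma$. Add to each term the supremum of its absolute value to make it nonnegative. Together with~\eqref{eq:norm}, this proves~\eqref{eq:rep}. By~\eqref{eq:resample}, under the measure defined by~\eqref{eq:rep} the configuration $\Psi(\omega)$ has the law of the non-defect particles. Since $\Psi$ preserves masses, we obtain the coupling with $N'$ equal to the number of defects.
\end{proof}

\section{Proof of the main theorem}

We now show that the model~\eqref{eq:rep} is bistable for $h$ in a suitable interval. Energies are measured in units of $\cE\coloneqq L\ell^d$.

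\subsubsection*{Dense packings}

Let $N_\ell$ be the largest size of a \emph{packing} of $B$, that is, a subset whose points are at mutual distance at least $1$. The limit $\rho\coloneqq\lim_{\ell\to\infty}N_\ell/\ell^d$ exists and is positive. We take $\ell$ so large that $|N_\ell-\rho\ell^d|\le\kappa^4\ell^d$ and that a spin has at most $\kappa^4\ell^d$ marginal clusters.

\begin{lemma}\label{lem:uniform}
Let $X$ be a packing of $B$. Let $\psi\colon B\to[0,1]$ be $(4/\ell)$-Lipschitz or the indicator of an axis-parallel cube. Then
\begin{equation*}
\Big|\sum_{x\in X}\psi(x)-\rho\int_B\psi\Big|\le N_\ell-|X|+\kappa^4\ell^d .
\end{equation*}
\end{lemma}

\begin{proof}
Divide $B$ into equal cubes of side about $\sqrt\ell$. As $\ell\to\infty$, each contains at most $\rho+o(1)$ points of $X$ per unit volume. So $\sum_{x\in X}\psi(x)\le\rho\int_B\psi+o(\ell^d)$, uniformly in $X$ and $\psi$. The same bound for $1-\psi$ gives the lower bound.
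\end{proof}

Define the \emph{deficiency} of a spin by
\begin{equation*}
\vartheta(\omega)\coloneqq\ell^{-d}\big(N_\ell-\#\{\text{free clusters of }\omega\}\big)+\kappa^4 .
\end{equation*}
Then $\kappa^4\le\vartheta\le C$, and a spin has at most $\vartheta\ell^d$ frozen clusters. Lemma~\ref{lem:uniform} applies to the anchors of all its clusters, or of its free clusters, with error at most $\vartheta\ell^d$.

A spin is \emph{good of sign $+$} if $\vartheta\le\kappa^2$ and all but at most $\kappa\ell^d$ of its free clusters have mass $1$. It is \emph{good of sign $-$} if the same holds with mass $M$. For small $\kappa$ these cases are exclusive. The remaining spins are \emph{bad}, and we give them the sign $+$.

Fix a set $X^*\subset B$ of at least $N_\ell-\kappa^4\ell^d$ points, at mutual distance at least $1+1/\ell$ and at distance at least $3$ from the complement of $B$. One obtains it by dilating an optimal packing of a slightly smaller cube. An \emph{ideal} spin has exactly one cluster anchored within $1/(4\ell)$ of each point of $X^*$, and no other clusters. These all have mass $1$ for $I^+$, and mass $M$ for $I^-$. All clusters of an ideal spin are free, so its deficiency is at most $2\kappa^4$ and it is good. By~\eqref{eq:norm},
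\begin{equation}\label{eq:ideal}
\pi(I^\pm)\ge1/C_\ell .
\end{equation}

\subsubsection*{Energy estimates}

Put
\begin{equation*}
e_0\coloneqq\alpha\rho\int_{\R^d}J(|y|)\,\diff y,\qquad h_0\coloneqq\frac{e_0}{2(M-1)},\qquad\mu\coloneqq4dL+h_0-\frac{e_0}2 .
\end{equation*}
Both $e_0$ and $h_0$ are positive multiples of $\kappa L$, with factors depending only on $d$. So $L\le\mu\le5dL$ for small $\kappa$.

\begin{lemma}\label{lem:energy}
There are translation-invariant site and edge terms $u,v_{ij}\ge0$ with
\begin{equation*}
K_{h_0}=\sum_iu(\omega_i)+\sum_{i\sim j}v_{ij}(\omega_i,\omega_j)-(\mu N_\ell+\kappa^4\cE)|\T|,
\end{equation*}
and a number $\tau=c\kappa^2\cE$, such that the following hold.
\begin{enumerate}[(1)]
\item $u\ge\tau$ on bad spins, and $v_{ij}\ge\tau$ if its arguments have different signs.
\item $u\le C\kappa^4\cE$ on ideal spins, $v_{ij}\le C\kappa^4\cE$ on $I^s\times I^s$, and $v_{ij}\le C\cE$ if one argument is ideal.
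\item $v_{ij}(\omega^*,\omega')\le v_{ij}(\omega,\omega')+C\kappa^3\cE$ if $\omega^*\in I^s$ and $\omega,\omega'$ are good of sign $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Splitting the interaction.} Call two clusters \emph{unlike} if exactly one is a monomer. Put $\mathsf q(\V x)=1/2$ for a monomer and $\mathsf q(\V x)=1$ otherwise. Then
\begin{equation*}
\min\big(m(\V x)m(\V y),2\big)=\mathsf q(\V x)+\mathsf q(\V y)+\tfrac12\ind{\text{unlike}} .
\end{equation*}
For $j=i$ or $j\sim i$, let $F_{ij}$ be the sum of $\frac\alpha2J(|x_1-y_1|)$ over unordered pairs of unlike free clusters, one in $\omega_i$ and one in $\omega_j$. Let
\begin{equation*}
A_{ij}\coloneqq\alpha\rho\sum_{\V x\in\omega_i}\mathsf q(\V x)\int_{B_j}J(|x_1-y|)\,\diff y .
\end{equation*}
Consider the sum of $g$ over pairs that are not both frozen. Write its part between adjacent blocks as $F_{ij}+A_{ij}+A_{ji}+T_{ij}$, and its part within a block as $F_{ii}+A_{ii}+T_{ii}$. With $\vartheta_i=\vartheta(\omega_i)$, there is a $C_1=C_1(d)$ such that
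\begin{equation}\label{eq:T}
|T_{ij}|\le C_1\kappa\cE(\vartheta_i+\vartheta_j),\qquad|T_{ii}|\le C_1\kappa\cE\vartheta_i .
\end{equation}
Indeed, for each $\V x$ we apply Lemma~\ref{lem:uniform} with $\psi=J(|x_1-\cdot|)$, and we note that $\alpha\ell^{2d}=\kappa\cE$. At most $C\ell^{2d}(\vartheta_i+\vartheta_j)$ pairs involve a frozen cluster, and each contributes an error of at most $2\alpha$. The diagonal terms $\V y=\V x$ contribute at most $C\alpha\ell^d$, which is covered because $\vartheta_i\ell^d\ge1$.

The sum of $A_{ij}$ over $j=i$ and $j\sim i$ is $e_0\sum_{\V x\in\omega_i}\mathsf q(\V x)$. By the choice of $h_0$ and $\mu$,
\begin{equation*}
-4dL-h_0m(\V x)+e_0\mathsf q(\V x)=-\mu+h_0\big(M-m(\V x)\big)\ind{m(\V x)\ge2}.
\end{equation*}
Let $|\omega_i|$ be the number of clusters in $\omega_i$, and put $R_i=h_0\sum_{\V x\in\omega_i}(M-m(\V x))\ind{m(\V x)\ge2}$. Let $E_{ij}$ be $\infty$ if two frozen clusters, one in $\omega_i$ and one in $\omega_j$, are incompatible, and $0$ otherwise. With $\tau$ to be chosen, define
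\begin{align*}
w_i&\coloneqq C_1\kappa\cE\vartheta_i+\tau\ind{\omega_i\text{ bad}},\\
u(\omega_i)&\coloneqq\mu(N_\ell-|\omega_i|)+\tfrac L2\mathsf j(\omega_i)+R_i+F_{ii}+T_{ii}+E_{ii}-\Delta w_i+\kappa^4\cE,\\
v_{ij}&\coloneqq F_{ij}+T_{ij}+E_{ij}+w_i+w_j .
\end{align*}
The identity for $K_{h_0}$ holds by construction. By~\eqref{eq:T} we have $v_{ij}\ge F_{ij}\ge0$, and $v_{ij}\ge\tau$ if either spin is bad. Since there are at most $\kappa^4\ell^d$ marginal clusters,
\begin{equation*}
\mu(N_\ell-|\omega_i|)+\tfrac L2\mathsf j(\omega_i)\ge\tfrac12\cE(\vartheta_i-2\kappa^4).
\end{equation*}
So for small $\kappa$,
\begin{equation}\label{eq:ulower}
u(\omega_i)\ge\tfrac14\cE\vartheta_i+R_i+F_{ii}-\Delta\tau\ind{\omega_i\text{ bad}} .
\end{equation}

\emph{Proof of (1).} Divide each block into $\lceil16\sqrt d\,\rceil^d$ equal \emph{tiles}. Points in equal or touching tiles are within distance $\ell/8$, so $J\ge1/2$ between them. If $\vartheta_i\le\kappa^2$, then by Lemma~\ref{lem:uniform} every tile of $B_i$ contains at least $c\ell^d$ free clusters.

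We claim that a bad spin has $\frac14\cE\vartheta_i+R_i+F_{ii}\ge c_2\kappa^2\cE$, with $c_2=c_2(d)>0$. This is clear if $\vartheta_i>\kappa^2$. It is also clear if more than $\kappa\ell^d/2$ clusters have mass strictly between $1$ and $M$, since then $R_i\ge h_0\kappa\ell^d/2$. In the remaining case, more than $\kappa\ell^d/2$ free clusters are monomers and more than $\kappa\ell^d/2$ are not. Record in each tile which of these two kinds is in the majority among its free clusters. If two touching tiles have different records, then $F_{ii}\ge c\alpha\ell^{2d}=c\kappa\cE$. Otherwise all tiles have the same record, and every free cluster of the other kind contributes at least $c\alpha\ell^d$ within its own tile. Then $F_{ii}\ge c\kappa^2\cE$. This proves the claim.

Take $\tau=c_2\kappa^2\cE/(\Delta+1)$. By~\eqref{eq:ulower}, $u\ge0$ always, and $u\ge\tau$ on bad spins. Finally, suppose $\omega_i$ and $\omega_j$ are good with different signs. Choose a tile of $B_i$ and a tile of $B_j$ that touch. For small $\kappa$, one contains at least $c\ell^d$ free monomers and the other at least $c\ell^d$ free clusters of mass $M$. Hence $v_{ij}\ge F_{ij}\ge c\kappa\cE\ge\tau$.

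\emph{Proof of (2).} An ideal spin has $\mathsf j=R_i=F_{ii}=0$ and $\vartheta_i\le2\kappa^4$. It has no frozen clusters, so $E_{ii}=E_{ij}=0$. Two ideal spins of the same sign have $F_{ij}=0$, and $F_{ij}\le C\kappa\cE$ always. The bounds now follow from~\eqref{eq:T}.

\emph{Proof of (3).} For good spins the terms $T_{ij}$, $w_i$ and $w_j$ are at most $C\kappa^3\cE$ in absolute value, and $E_{ij}$ vanishes when one spin is ideal. It remains to compare the terms $F_{ij}$. At most $\kappa\ell^d$ free clusters $\V y$ of $\omega'$ are unlike those of $\omega^*$, and only they contribute to $F_{ij}(\omega^*,\omega')$. Fix such a $\V y$. Let $X$ be the set of anchors of the free clusters of $\omega$ that have the same mass as those of $\omega^*$. Then $|X|\ge N_\ell-2\kappa\ell^d$. By Lemma~\ref{lem:uniform}, the sum of $J(|x-y_1|)$ over the anchors $x$ of $\omega^*$ exceeds the sum over $x\in X$ by at most $3\kappa\ell^d$. Therefore
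\begin{equation*}
F_{ij}(\omega^*,\omega')\le F_{ij}(\omega,\omega')+\tfrac\alpha2\cdot\kappa\ell^d\cdot3\kappa\ell^d=F_{ij}(\omega,\omega')+\tfrac32\kappa^3\cE .\qedhere
\end{equation*}
\end{proof}

\subsubsection*{The jump in the density}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D$ be given by~\eqref{eq:D}, and let $\phi$ be as in Proposition~\ref{prop:rep}. Put $P(h)=p(\eps^{-d}e^h)$ and $h_1=\kappa^3L$. The function $P$ is convex, and its one-sided derivatives $P'_\pm$ are the densities. Let $m(\omega_i)\le MN_\ell$ be the total mass of a spin. Then $K_h=K_{h_0}-(h-h_0)\sum_im(\omega_i)$.

\emph{Bistability.} Let $|h-h_0|\le2h_1$. Up to an additive constant, $K_h$ is obtained from Lemma~\ref{lem:energy} by adding to $u$ the quantity
\begin{equation*}
2h_1MN_\ell-(h-h_0)m(\omega_i)\in[0,C\kappa^3\cE].
\end{equation*}
Since $\tau=c\kappa^2\cE$, we can fix $\kappa$ so small that all the error terms $C\kappa^3\cE$ are at most $b\tau$. Next we fix $\ell$. Finally, $\tau\to\infty$ as $\delta\to0$, so for small $\delta$ we have $\tau\ge\tau_0$, $C\cE\le\tau^2$ and $C_\ell\le\kappa^4\cE\le b\tau$. By Lemma~\ref{lem:energy},~\eqref{eq:ideal} and Proposition~\ref{prop:rep}, the model~\eqref{eq:rep} is then $\tau$-bistable for every $n$.

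\emph{A forbidden interval.} Suppose in addition that $P$ is differentiable at $h$. By Theorem~\ref{thm:peierls} and Markov's inequality, with probability at least $1/2$ both of the following hold: $N'\le4|\T|$, and all but a fraction $4e^{-\tau/4}$ of the spins are good and have the sign of $\omega_0$. A good spin has total mass within $C\kappa\ell^d$ of $\rho\ell^d$ or of $M\rho\ell^d$, according to its sign. So on this event the number of particles per unit volume is within $C\kappa$ of $\rho$ or of $M\rho$. Letting $n\to\infty$ and using Lemma~\ref{lem:standard}, we find
\begin{equation}\label{eq:gap}
|P'(h)-\rho|\le C\kappa\qquad\text{or}\qquad|P'(h)-M\rho|\le C\kappa .
\end{equation}

\emph{Both values occur.} Put $P_0=\mu N_\ell\ell^{-d}$. Since $u$, $v_{ij}$ and $f_X$ are nonnegative,~\eqref{eq:rep} gives $P(h_0)\le P_0+C\kappa^4L$. Restricting~\eqref{eq:rep} to spins in $I^-$, or in $I^+$, and using~\eqref{eq:ideal} and Lemma~\ref{lem:energy}(2), gives
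\begin{equation*}
P(h_0+h_1)\ge P_0+h_1M\rho-C\kappa^4L,\qquad P(h_0-h_1)\ge P_0-h_1\rho-C\kappa^4L .
\end{equation*}
By convexity, $P'_-(h_0+h_1)\ge M\rho-C\kappa$ and $P'_+(h_0-h_1)\le\rho+C\kappa$. Hence
\begin{equation*}
h_c\coloneqq\inf\{h: P'_+(h)>(1+M)\rho/2\}
\end{equation*}
lies in $[h_0-h_1,h_0+h_1]$. At points of differentiability just below $h_c$ the first alternative in~\eqref{eq:gap} holds, and just above $h_c$ the second holds. Such points are dense, so
\begin{equation*}
|P'_-(h_c)-\rho|\le C\kappa,\qquad|P'_+(h_c)-M\rho|\le C\kappa .
\end{equation*}
As $M\ge3$ and $\kappa$ is small, $P'_+(h_c)\ge2P'_-(h_c)>0$. Lemma~\ref{lem:standard} provides the two Gibbs measures.

Finally, rescale all lengths by $4/\ell$. This multiplies activities and densities by a constant and maps $D$ into $[0,1]$. By Proposition~\ref{prop:shells}, the complement of the image in $[0,1]$ has measure at most $4\eps/\ell+4/\alpha$. This tends to zero as $\delta\to0$, so it can be made smaller than $\eta$.
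\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:count}}\label{apx:count}

Call $Q\subset\T$ \emph{simple} if $Q$ and its complement are non-empty and connected. We first show that there is a $K=K(d)$ such that, for all $i\ne j$ and all $k$, at most $K^k$ simple sets $Q$ satisfy $j\in Q$, $i\notin Q$ and $|\partial Q|=k$. We adapt the cycle-space argument of Tim\'ar~\cite{Timar} to the torus.

Declare two edges adjacent if they lie in a common triangle, and split $\partial Q$ into components for this relation. The relation has bounded degree, so at most $K_1^k$ connected sets of $k$ edges contain a given edge, where $K_1=K_1(d)$. Every triangle meets $\partial Q$ in zero or two edges, and the same is therefore true for each component.

Suppose some component $\Gamma$ has fewer than $n$ edges. In each coordinate direction there are $n^{d-1}\ge n$ disjoint straight loops around the torus, so one of them avoids $\Gamma$. These $d$ loops and the triangles generate the cycle space over $\Z/2\Z$. Hence $\Gamma$ meets every cycle in an even number of edges, which means that $\Gamma=\partial Q'$ for some set $Q'$. Both $Q$ and its complement are connected by edges outside $\Gamma$. So $Q'$ is one of these two sets, and $\Gamma=\partial Q$.

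Thus either $\partial Q$ has a single component, or each of its components has at least $n$ edges. In the first case, all endpoints of $\partial Q$ lie within distance $k$ of any one of them. So does $i$ or $j$, because the complement of such a ball is empty or connected when $d\ge2$. This leaves at most $2\Delta(2k+1)^dK_1^k$ choices. In the second case there are at most $k/n$ components. Choosing their sizes and one edge of each leaves at most $2^k(\Delta n^d)^{k/n}K_1^k$ choices. Since $\sup_n n^{d/n}<\infty$ and $\partial Q$ determines $Q$, the claim follows. Consequently, for large $\tau$,
\begin{equation}\label{eq:simple}
\sum_{Q\text{ simple},\ j\in Q,\ i\notin Q}e^{-\tau|\partial Q|/2}\le e^{-\tau/3}.
\end{equation}

Now let $A\in\mathcal A(i,Y)$. Each component of $\T\setminus A$ is simple, meets $Y$ and avoids $i$, and $\partial A$ is the disjoint union of the boundaries of these components. Fix an order on $Y$. List the components by repeatedly taking the one that contains the first site of $Y$ not yet covered. That site is determined by the components already listed. The list is non-empty, and it ends exactly when $Y$ is covered. By~\eqref{eq:simple}, the choices at each step have total weight at most $e^{-\tau/3}\le1$. Induction on the number of uncovered sites shows that all lists together have weight at most $e^{-\tau/3}$.\qed

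\section{Proof of Lemma~\ref{lem:defects}}\label{apx:defects}

Let $\zeta=\int_{|x|\in D}e^{-\phi(|x|)}\,\diff x$, so that $\zeta\le C_\ell\eta'$. The activity is bounded by $\eps^{-d}e^L$. The two-point correlation function is at most $\lambda^2e^{-\phi}$, so the expected number of defects is at most $\lambda^2\zeta\ell^d|\T|$. This is at most $|\T|$ for small $\eta'$.

The factor $\Xi(\mathcal X)$ is the total weight of the configurations $\mathcal Y$ with two properties: every particle of $\mathcal Y$ is at a distance in $D$ from another particle of $\mathcal Y$, and no distance between $\mathcal X$ and $\mathcal Y$ is in $D$. Classify $\mathcal Y$ by the set of blocks that it meets, and split this set into connected components. The range is at most $\ell/4$, so the weight and both conditions factor over the components. Hence
\begin{equation*}
\Xi(\mathcal X)=\sum_{\{\Gamma_1,\dots,\Gamma_k\}}\ \prod_{a=1}^kw(\Gamma_a),
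\end{equation*}
where the sum is over families of connected sets at mutual distance at least two. Here $w(\Gamma)\ge0$ is the weight of those $\mathcal Y$ that meet exactly the blocks of $\Gamma$. It depends only on the particles of $\mathcal X$ in blocks within distance one of $\Gamma$.

Choose $\Gamma'\subset\Gamma$ with $|\Gamma'|\ge|\Gamma|/5^d$ whose sites are at mutual distance at least three. Each block of $\Gamma'$ contains a particle of $\mathcal Y$ that is at a distance in $D$ from another one, and the pairs so obtained are disjoint. Keep the Boltzmann factors of these pairs and bound all others by $1$. This gives
\begin{equation*}
w(\Gamma)\le e^{\lambda\ell^d|\Gamma|}\big(\lambda^2\ell^d\zeta\big)^{|\Gamma'|}.
\end{equation*}
So for any $\eps_0>0$, a small enough $\eta'$ ensures that $w(\Gamma)\le\eps_0^{|\Gamma|}$ for all $\Gamma$, $\mathcal X$ and $n$.

We now apply the Koteck\'y--Preiss theorem~\cite{KP}. For polymers of this kind it states that, given $K$, there is an $\eps_0=\eps_0(K,d)>0$ such that the bounds $|w(\Gamma)|\le\eps_0^{|\Gamma|}$ imply $\log\Xi=\sum_\Gamma\Phi_\Gamma$ with $|\Phi_\Gamma|\le e^{-K|\Gamma|}$. The term $\Phi_\Gamma$ collects the part of the cluster expansion whose polymers have union $\Gamma$. It vanishes unless $\Gamma$ is connected, and it depends only on the weights of subsets of $\Gamma$. At most $C^k$ connected sets of size $k$ contain a given site, so a large $K=K(d)$ gives $\sum_{\Gamma\ni i}\sup|\Phi_\Gamma|\le1$.\qed

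\end{document}
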